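# On the spectrum of the higher-rank XXZ chain at root of unity

Claude

*Autonomous unpublished manuscript*

## Abstract

At root of unity the XXZ transfer matrix has exponentially large degeneracies. Miao, Lamers and Pasquier described them for the spin-½ chain by means of a Q operator, and left higher rank open. We determine the spectrum of the $U_q(\widehat{\mathfrak{gl}}_m)$ chain for every $m$, every root of unity with $q^2\neq1$, every diagonal twist and every weight sector. The Wronskian relation for the Q functions is replaced by a version twisted by a unipotent matrix. Its solutions form irreducible families labelled by aperiodic multisegments, and the characteristic polynomial of the transfer matrix is a product over these families. The exponents in this product are characteristic-cycle multiplicities of Schubert cells in the thick affine flag variety. We also derive a product formula for towers of Fabricius–McCoy strings, and count the distinct eigenvalues in commensurate sectors.

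## 1 Introduction

The transfer matrix of an integrable spin chain generates its conserved charges. At generic anisotropy its eigenvalues are encoded in polynomials, the Q functions, subject to a Wronskian relation. When $q$ is a root of unity and the twist is resonant this relation degenerates, and many eigenvalues coincide.

For the spin-½ XXZ chain the degeneracies were traced to the loop algebra of $\mathfrak{sl}_2$ [2], and related to exact strings and Drinfeld polynomials [3–5]. Miao, Lamers and Pasquier [1] constructed the Q operator at root of unity, proved an interpolation formula that fixes the string centres, and arranged the eigenstates in descendant towers. They assumed completeness and analysed the full spectrum case by case. More recently, lower bounds on the degeneracy of the ferromagnetic energy were proved in [6], and an Onsager symmetry was constructed in [7].

Both [1] and [7] list higher rank as an open problem. There a loop symmetry is known [8], but the complete descriptions of the spectrum known to us require generic parameters [9,10].

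In this article we treat all ranks, twists and sectors at once. We give equations whose solutions are exactly the eigenvalues, also for the homogeneous chain. We classify the irreducible families of solutions and determine the degeneracy of each family in each sector. The degeneracies are local invariants of affine Schubert varieties, and depend only on a pair of affine permutations.

Several tools are borrowed:

- The triples of Section 3 are $q$-opers in the sense of [11], and Proposition 3 is known in substance [9,10].
- Section 5 adapts the specialisation construction of the Springer action [13–15] from finite to thick affine flag varieties.
- Hecke modifications were used by Hausel and Hitchin [12] in a related computation of multiplicities in nilpotent cones.
- Aperiodic multisegments label the simple modules of affine Hecke algebras at root of unity [18]. The removal of boxes in Appendix A follows [19].

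**Outline.** Section 2 defines the model and states the main result. Sections 3–5 contain the proof, with one step in Appendix A. Sections 6 and 7 give applications and examples. We conclude in Section 8.

## 2 Motivation and main result

### 2.1 The spin chain

Fix $m\ge2$, and let $t=q^2$ have order $\ell\ge2$. The R-matrix on $\mathbb C^m\otimes\mathbb C^m$ is

$$R(u)=(1-tu)\sum_i e_{ii}\otimes e_{ii}+q(1-u)\sum_{i\ne j}e_{ii}\otimes e_{jj}+(1-t)\sum_{i<j}\bigl(u\,e_{ij}\otimes e_{ji}+e_{ji}\otimes e_{ij}\bigr).$$

For an invertible twist $\kappa=\mathrm{diag}(\kappa_1,\dots,\kappa_m)$ and inhomogeneities $z_1,\dots,z_N\in\mathbb C^*$, put

$$\mathbf T(z)=\mathrm{tr}_0\bigl[\kappa_0\,R_{0N}(z/z_N)\cdots R_{01}(z/z_1)\bigr],\qquad T_0(z)=\prod_{a=1}^N(1-z/z_a).\tag{2.1}$$

We assume $z_a\ne tz_b$ for all $a,b$, which allows the homogeneous chain. Let $\Phi$ be the set of the resulting polynomials $T_0$.

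The transfer matrix preserves the sector $\lambda=(\lambda_1,\dots,\lambda_m)$ in which $\lambda_i$ sites have colour $i$. There we set

$$x_i=\kappa_i\,q^{N-\lambda_i}.$$

The twist is *resonant* if $x_i^\ell=x_j^\ell$ for some $i\ne j$. For $m=2$ this is the commensurate twist of [1].

Away from resonance the spectrum is given by polynomials $Q_i$ of degree $\lambda_i$ with

$$\det\bigl(x_i^{\,j-1}Q_i(t^{j-1}z)\bigr)_{i,j=1}^m\;\propto\;T_0(z).\tag{2.2}$$

At resonance this description fails. For instance, (2.2) has no solution if $x_1=x_2$, since the left-hand side then vanishes at $z=0$.

### 2.2 Twisted Wronskian relation

A *segment* is a pair $(x,k)\in\mathbb C^*\times\mathbb Z$. It has *length* $k$, *exponent* $x$ at $0$ and exponent $xt^k$ at $\infty$. We view it as the line bundle $\mathcal O(k)$ on $\mathbb P^1$, whose sections are the polynomials of degree at most $k$, with the operator $(\gamma f)(z)=xf(tz)$.

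A *multisegment* $E=\{(x_i,k_i)\}$ is a multiset of $m$ segments, viewed as their direct sum. It is *periodic* if it contains $(x,k),(xt,k),\dots,(xt^{\ell-1},k)$ for some $x$ and some $k\ge1$. It is *admissible* if it is not periodic and all its lengths are non-negative. The sector $\lambda$ defines the multisegment $E_\lambda=\{(x_i,\lambda_i)\}$.

The algebra $\mathrm{End}(E)$ consists of the polynomial matrices $\Theta$ with

$$\deg\Theta_{ij}\le k_i-k_j,\qquad x_i\,\Theta_{ij}(tz)=x_j\,\Theta_{ij}(z).$$

Take a unipotent $\Theta\in\mathrm{End}(E)$ and put $\sigma=\Theta\gamma$. Let $F=(F_1,\dots,F_m)$ be a column of polynomials with $\deg F_i\le k_i$. We call $(\Theta,F)$ a *solution of type* $E$ if

$$\det(F,\sigma F,\dots,\sigma^{m-1}F)=c\,T_0(z),\qquad c\neq0.\tag{2.3}$$

A solution defines the polynomial

$$T(z)=c^{-1}\det(F,\sigma F,\dots,\sigma^{m-2}F,\sigma^mF).\tag{2.4}$$

For $\Theta=1$ we recover (2.2) and the usual eigenvalue formula.

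### 2.3 Affine permutations

Segments with the same value of $x^\ell$ form a *class*. Suppose first that there is only one class, and rescale so that each $x$ is a power $t^a$. The segment $(t^a,k)$ is then the interval $[a,a+k]$, up to translation by $\ell$. There is a nonzero map from one segment to another exactly when a translate of the first lies inside the second.

Fix the exponents at $0$ and $\infty$ and the total length. List all translates of the left ends as a weakly increasing sequence $(\alpha_j)_{j\in\mathbb Z}$, and those of the right ends as $(\beta_j)_{j\in\mathbb Z}$. Index them so that $\sum_{j=1}^m(\beta_j-\alpha_j)$ is the total length.

Let $W$ be the affine symmetric group, consisting of the bijections $v$ of $\mathbb Z$ with $v(j+m)=v(j)+m$ and $\sum_{j=1}^m(v(j)-j)=0$. Each $v\in W$ gives a multisegment

$$E(v)=\{[\alpha_j,\beta_{v(j)}]:1\le j\le m\}.$$

Every multisegment $E$ with the fixed data arises in this way, from a double coset of finite parabolic subgroups. Let $v_E$ be the longest element of that double coset.

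The group $W$ also labels the Schubert cells $X_v$ of Kashiwara's thick affine flag variety [17]. The codimension of $X_v$ is the length $|v|$, and its closure is the union of the $X_y$ with $y\ge v$ in the Bruhat order. Let $\mathrm{Eu}_v$ be the local Euler obstruction [20] of this closure. Define integers $c(u,v)$ by the triangular system

$$\mathbf 1_{X_u}=\sum_{v\ge u}(-1)^{|v|-|u|}\,c(u,v)\,\mathrm{Eu}_v .\tag{2.5}$$

Thus $c(u,v)$ is the multiplicity of the conormal variety of $X_v$ in the characteristic cycle of $X_u$. It can be computed in a transversal slice of dimension $|v|$.

For $E'=E(u)$ we put

$$K(E',E)=c(u,v_E),$$

and we write $E\ge E'$ if $v_E\ge u$. Independence of the choice of $u$ will follow from the proof.

With several classes, $K$ is the product over the classes and $E\ge E'$ is required in each class. We put $K=0$ unless the exponents and total lengths agree class by class.

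### 2.4 Main result

**Theorem 1.** *Let $E$ range over the multisegments of total length $N$.*

*(i) A solution of type $E$ exists for some $T_0\in\Phi$ if and only if $E$ is admissible.*

*(ii) For each admissible $E$ there is an irreducible polynomial $\Xi_E(Y,z)$, monic in $Y$, with coefficients regular on $\Phi$. For generic $T_0$ its roots are simple, and they are the polynomials (2.4) given by the solutions of type $E$. Distinct $E$ with the same exponents at $0$ then have no root in common.*

*(iii) For every twist, every sector and every $T_0\in\Phi$,*

$$\det\bigl(Y-\mathbf T(z)\bigr)\big|_{\lambda}=\prod_{E\ \mathrm{admissible}}\Xi_E(Y,z)^{K(E_\lambda,E)}.\tag{2.6}$$

*(iv) $K(E_\lambda,E)>0$ if and only if $E\ge E_\lambda$. For every $T_0\in\Phi$, the eigenvalues of $\mathbf T(z)$ in the sector $\lambda$ are exactly the polynomials (2.4) given by the solutions of types $E\ge E_\lambda$.*

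For generic inhomogeneities, an eigenvalue of type $E$ therefore has algebraic multiplicity exactly $K(E_\lambda,E)$. Comparing degrees in (2.6) gives a triangular system for the numbers $\deg_Y\Xi_E$.

## 3 Fusion relations and Q functions

In this section $t\ne0,1$ is arbitrary. Here and below we use moduli stacks. Dimensions, closures and multiplicities may all be read in smooth finite-dimensional charts.

### 3.1 Fusion relations and vector bundles

A *pair* $(V,\sigma)$ consists of a vector bundle $V$ of rank $m$ on $\mathbb P^1$ and a lift $\sigma$ of the rotation $z\mapsto tz$. Thus $\sigma(gf)=g(tz)\,\sigma f$ for a function $g$ and a section $f$.

A *triple* $(V,\sigma,F)$ has in addition a global section $F$. Writing $f_j=\sigma^jF$, we require that $f_0\wedge\dots\wedge f_{m-1}$ has the divisor of some $T_0\in\Phi$. In particular $\deg V=N$. Cramer's rule gives polynomials $T_k$ of degree at most $N$ with

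$$\sum_{k=0}^m(-1)^k\,T_k(z)\,f_{m-k}=0.\tag{3.1}$$

For the triples of Section 2.2, $T_1$ is the polynomial (2.4).

**Lemma 2.** *The moduli space of triples is isomorphic to the space of tuples $(T_0,\dots,T_m)$ of polynomials of degree at most $N$ such that $T_0\in\Phi$, $T_m$ is a nonzero multiple of $T_0(tz)$, and*

$$T_0(z)\,T_{k+1}(tz)\equiv T_1(tz)\,T_k(z)\pmod{T_0(tz)},\qquad 1\le k<m.\tag{3.2}$$

*Proof.* For a triple, $f_1\wedge\dots\wedge f_m$ has the divisor of $T_0(tz)$, which gives the form of $T_m$. Since $T_0(z)$ and $T_0(tz)$ are coprime, $f_0,\dots,f_m$ generate $V$. Apply $\sigma$ to (3.1) and eliminate $f_m$. With $T_{m+1}=0$ we get

$$T_0(z)T_0(tz)\,f_{m+1}=\sum_{k=1}^m(-1)^{k-1}\bigl[T_1(tz)T_k(z)-T_0(z)T_{k+1}(tz)\bigr]f_{m-k}.\tag{3.3}$$

Near a zero of $T_0(tz)$ the sections $f_0,\dots,f_{m-1}$ form a basis. So the regularity of $f_{m+1}$ is equivalent to (3.2).

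Conversely, given the polynomials, let $f_0,\dots,f_{m-1}$ be the standard basis of $\mathcal O^m$. Define the rational section $f_m$ by (3.1) and put $V=\mathcal O^m+\mathcal Of_m$. Since $T_m$ is invertible modulo $T_0$, we have $V/\mathcal O^m\cong\mathcal O/(T_0)$.

Define $\sigma$ on rational sections by $\sigma f_j=f_{j+1}$. Away from the zeroes of $T_0(tz)$, the shift of (3.1) shows that $f_{m+1}\in V$. At these zeroes the same follows from (3.2) and (3.3). Hence $\sigma V\subset V$, with equality because the degrees agree. The two constructions are mutually inverse and work in families. ∎

Evaluating (3.1) at $0$ gives $T_k(0)=e_k(x)$, the elementary symmetric polynomials in the eigenvalues $x_i$ of $\sigma$ on the fibre $V_0$. By (3.2), *the triple is therefore determined by $T_0$, $T_1$ and the $x_i$, and depends regularly on them.*

### 3.2 Non-resonant twist

We use the standard fusion hierarchy [21], collected in [9]. The gradation used there differs from ours by a conjugation of the transfer matrices.

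Take $q$ and the $z_a$ generic. Consider the transfer matrix whose auxiliary space is the $k$th exterior power, and divide it by $T_0(z/t)\cdots T_0(z/t^{k-1})$. The results $\mathbf T_k(z)$ are commuting polynomials of degree at most $N$ with the following properties:

- $\mathbf T_1=\mathbf T$ and $\mathbf T_m=x_1\cdots x_m\,T_0(tz)$.
- They satisfy (3.2).
- $\mathbf T_k/T_0$ equals $e_k(x_1,\dots,x_m)$ at $0$, and $e_k(x_1t^{\lambda_1},\dots,x_mt^{\lambda_m})$ at $\infty$.

**Proposition 3.** *Suppose that $x_i/x_j\notin t^{\mathbb Z}$ for $i\neq j$. The eigenvalues of $\mathbf T(z)$ in the sector $\lambda$ are the polynomials (2.4) given by the monic solutions of (2.2), counted with multiplicity.*

*Proof.* Normalise the determinant in (2.2) to be monic. We obtain a weighted homogeneous map $\mathbb C^N\to\mathbb C^N$ from the coefficients of the $Q_i$ to those of the determinant.

If $Q_i$ has lowest power $z^{n_i}$, the determinant has lowest power $z^{\sum n_i}$, with a nonzero Vandermonde coefficient. So the only preimage of $z^N$ is $Q_i=z^{\lambda_i}$. The map is therefore finite and flat, of degree $N!/\prod\lambda_i!$. Both characteristic polynomials in the statement depend regularly on the parameters, and it suffices to treat very general $q$, $x_i$ and $z_a$.

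By Lemma 2, each joint eigenvalue of the $\mathbf T_k$ gives a triple. The Harder–Narasimhan filtration of $V$ is $\sigma$-stable, so $\sigma$ can be written as a triangular polynomial matrix. Its off-diagonal entries can be removed, since $p(z)\mapsto x_ip(tz)-x_jp(z)$ is bijective on polynomials of bounded degree. Thus $V$ is a sum of segments $(x_i,k_i)$. The values at $\infty$ force $k_i=\lambda_i$, so every eigenvalue comes from a solution of (2.2).

As $q\to1$, the operator $\mathbf T(z_a)/T_0(tz_a)$ tends to $\kappa$ acting at site $a$. The spectrum is therefore generically simple. Its $N!/\prod\lambda_i!$ eigenvalues exhaust the solutions. ∎

## 4 Factorisation of the characteristic polynomial

From now on $t$ has order $\ell$ again.

### 4.1 Pairs at root of unity

For any pair, $\sigma^\ell$ is $\mathcal O$-linear, with constant characteristic polynomial $\prod_i(y-x_i^\ell)$. Let $\Theta$ be the unipotent $\ell$th root of its unipotent part, and put $\gamma=\Theta^{-1}\sigma$.

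On each eigenspace of $\gamma^\ell$, a multiple of $\gamma$ generates an action of $\mathbb Z/\ell$. Averaging splits the Harder–Narasimhan filtration, so $(V,\gamma)$ is a sum of segments. We call this multisegment the *type* of the pair. The triples of type $E$ are precisely the solutions of type $E$, up to $\mathrm{Aut}(E)$.

Let $\mathcal N_E$ be the stack of pairs of type $E$. Modulo its radical, $\mathrm{End}(E)$ is a product of matrix algebras whose sizes add up to $m$. Its unipotent elements thus form an irreducible variety of codimension $m$. Dividing by $\mathrm{Aut}(E)$, we see that *every $\mathcal N_E$ is irreducible of dimension $-m$.*

### 4.2 Approaching the resonance

Choose distinct numbers $\delta_i$ and put $x_i(\epsilon)=x_i(1+\epsilon\delta_i)$, with $\epsilon$ in a small disc. For $\epsilon\ne0$ this twist is non-resonant.

Let $\mathcal P$ be the stack, over the disc, of pairs for which $\sigma^\ell$ has eigenvalues $x_i(\epsilon)^\ell$. Taking $\ell$th roots as above, we write $\sigma=(1+\theta)\gamma$. Here $\gamma^\ell=x_i^\ell$ on each class, and $\theta\in\mathrm{End}(V,\gamma)$ has eigenvalues $\epsilon\delta_i$.

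For $\lambda\in\mathbb Z^m$, let $\Lambda_\lambda\subset\mathcal P$ be the closure of the family $\{(x_i(\epsilon),\lambda_i)\}$, $\epsilon\ne0$. Its *limit* is the cycle of its fibre at $\epsilon=0$. This has pure dimension $-m$, so

$$\lim\Lambda_\lambda=\sum_E\mu(E_\lambda,E)\,[\overline{\mathcal N}_E]\tag{4.1}$$

for some non-negative integers $\mu$. In Section 5 we prove that $\mu=K$.

### 4.3 Proof of Theorem 1

Part (i) is proved in Appendix A.

The bundle of a triple is generated by global sections, so $H^1(V)=0$. The map that forgets $F$ is therefore smooth, and its fibres are open subsets of $H^0(V)\cong\mathbb C^{N+m}$. Let $Z_E$ be the preimage of $\overline{\mathcal N}_E$. By (i) it is nonempty exactly for admissible $E$, and it is then irreducible of dimension $N$.

Let $\mathcal X_\lambda$ be the preimage of $\Lambda_\lambda$. Limits commute with smooth pull-back, so

$$\lim\mathcal X_\lambda=\sum_E K(E_\lambda,E)\,[Z_E].\tag{4.2}$$

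By Lemma 2 and the observation after it, $(T_0,\epsilon,T_1)$ embeds $\mathcal X_\lambda$ as a closed subvariety. For $\epsilon\ne0$, Proposition 3 says that $T_1$ is an eigenvalue of $\mathbf T(z)$. Its coefficients are therefore locally bounded over $\Phi\times\text{disc}$, and $\mathcal X_\lambda$ is finite over this base.

Taking $E_\lambda=E$, we find that $Z_E$ is finite over $\Phi$. By its dimension it is also surjective. Define $\Xi_E$ as the product of $Y-T_1(z)$ over a generic fibre of $Z_E\to\Phi$. Its coefficients extend regularly to the smooth variety $\Phi$.

A generic fibre consists of triples of type exactly $E$. Different triples with the same exponents at $0$ have different $T_1$, and $Z_E$ is irreducible. This proves (ii).

For $\epsilon\ne0$ the characteristic polynomial of $\mathbf T(z)$ is the product of $Y-T_1(z)$ over a fibre of $\mathcal X_\lambda$. Fix a generic $T_0$ and let $\epsilon\to0$. By (4.2), exactly $K(E_\lambda,E)$ points converge to each point of the fibre of $Z_E$. This gives (2.6) for generic $T_0$, and by continuity on all of $\Phi$.

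For (iv), the standard perverse sheaf on $X_u$ contains the intersection complex of $\overline X_v$ with multiplicity $P_{u,v}(1)$, where $P_{u,v}$ is the Kazhdan–Lusztig polynomial [17]. Characteristic cycles of perverse sheaves are effective, so

$$c(u,v)\ge P_{u,v}(1)\ge1\qquad\text{for }u\le v.\tag{4.3}$$

Finally, $Z_E\to\Phi$ is a finite surjection from an irreducible variety to a smooth one, so it is open. Hence for every $T_0$ the roots of $\Xi_E$ are the values of $T_1$ on the fibre of $Z_E$. This fibre contains all triples of type $E$, and only triples of types $\ge E$. Part (iv) follows. ∎

## 5 Multiplicities and the affine flag variety

It remains to prove that $\mu=K$. The stack $\mathcal P$ is a product over the classes. We may therefore assume that there is one class and that $\gamma^\ell=1$.

### 5.1 Adding flags

Let $\mathcal B$ be the stack of bundles $(V,\gamma)$ with the given exponents and degree, equipped with a complete flag in each eigenspace of $\gamma$ on $V_0$ and on $V_\infty$. In the coordinate $w=z^\ell$, such an object is a rank $m$ bundle with a complete periodic chain of lattices at $0$ and at $\infty$.

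So $\mathcal B$ is the quotient of the thick affine flag variety by an Iwahori subgroup, and its points are the cells $X_v$. The point $v$ is the sum of the intervals $[\alpha_j,\beta_{v(j)}]$, with flags ordered by $j$ at $0$ and by $-v(j)$ at $\infty$.

Consider endomorphisms $\theta$ that preserve the flags. By Serre duality, using the form $dw/w$, those with zero diagonal at both points form the cotangent stack $T^*\mathcal B$. It is the union of the conormal bundles of the cells, whose closures we denote by $T^*_v$. Prescribing other diagonals gives twisted cotangent bundles.

If the diagonal at $\infty$ is $\epsilon\delta$ with $\epsilon\ne0$, then $V$ splits into eigenlines of $\theta$. There is thus exactly one such object over each $u\in W$. Let $C_u$ be the limit of this family. Over the cell $X_u$ itself the family is an affine bundle over the disc, so

$$C_u=[T_u^*]+\sum_{v>u}c'(u,v)\,[T^*_v].\tag{5.1}$$

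We compare this with (4.1). Let $E(u)=E_\lambda$, and number the $\delta_i$ by the positions of the summands at $\infty$.

A cyclic operator with an ordered list of eigenvalues has a unique compatible invariant flag, which depends regularly on these data. So the families defining $C_u$ and $\Lambda_\lambda$ are isomorphic on the open set where $\theta$ is cyclic on each eigenspace of $\gamma$ at $0$ and $\infty$.

This open set contains the generic point of each $\mathcal N_E$. Indeed, segments with the same exponent at $0$, or at $\infty$, are totally ordered by maps that do not vanish at that point. The resulting flags put longer segments first at both ends, which gives the element $v_E$. Hence

$$\mu(E_\lambda,E)=c'(u,v_E).$$

### 5.2 Reflections

**Lemma 4.** $c'(u,v)=c(u,v)$.

*Proof.* Normalise characteristic cycles by $CC(\mathrm{Eu}_v)=(-1)^{|v|}[T_v^*]$. Let $h_u$ be the function on $W$ with $CC(h_u)=(-1)^{|u|}C_u$. By (5.1), $h_u(u)=1$ and $h_u$ vanishes outside $\{v\ge u\}$. By (2.5), we must show that $h_u=\mathbf 1_{X_u}$.

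Let $s$ be any simple reflection, the affine one included. Forgetting the corresponding lattice at $0$ defines a $\mathbb P^1$-bundle $p:\mathcal B\to\mathcal B_s$. The fibre through $v$ consists of a point and an affine line, which lie in the two cells $v$ and $vs$. Integration against the Euler characteristic gives

$$(p^*p_*h)(v)=h(v)+h(vs).\tag{5.2}$$

The fibre is $\mathbb P(U)$ for a two-dimensional space $U$ on which $\theta$ acts, and the forgotten lattice is an invariant line in $U$. For $\epsilon\ne0$ we can replace this line by the other eigenline. This is an isomorphism of twisted cotangent bundles, and it carries the family for $u$ to the family for $us$.

Over a smooth chart of $\mathcal B_s$, this isomorphism is locally the identity times the corresponding isomorphism for $\mathbb P^1$. The limit of its graph is therefore the diagonal plus the component $S=\{\theta|_U=0\}$, each with multiplicity one [15, §3.4]. Specialisation commutes with convolution [15, Theorem 2.7.23], so

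$$C_{us}=C_u+S*C_u.$$

The component $S$ is the conormal bundle of $\mathcal B\times_{\mathcal B_s}\mathcal B$. Characteristic cycles are compatible with proper push-forward and smooth pull-back [16, §9.4], which gives

$$S*CC(h)=-CC(p^*p_*h).$$

The sign can be read off on $\mathbb P^1$, where $S$ sends a cotangent fibre to the zero section. Together with (5.2) we obtain

$$h_{us}(v)=(p^*p_*h_u-h_u)(v)=h_u(vs).$$

Hence $h_u(v)=h_e(vu^{-1})$. For $y\ne e$, the support condition now gives $h_e(y)=h_{y^{-1}}(e)=0$. Therefore $h_u=\mathbf 1_{X_u}$. ∎

This completes the proof of Theorem 1.

## 6 Applications at root of unity: general results

### 6.1 Towers of Fabricius–McCoy strings

Since $K$ is a product over the classes, we again take one class. Fix the ordered exponents $x_i=t^{a_i}$, and collect the degeneracies of a family in all sectors in

$$G_E(y)=\sum_{\lambda\in\mathbb Z^m}K(E_\lambda,E)\,y_1^{\lambda_1}\cdots y_m^{\lambda_m}.$$

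Call $E$ *nested* if it has representatives $[a_1,b_1]\supseteq\dots\supseteq[a_m,b_m]$. We choose them with $0\le a_{i+1}-a_i<\ell$, and put

$$d_i=\Bigl\lfloor\frac{b_i-b_{i+1}}{\ell}\Bigr\rfloor,\qquad b_i^\circ=b_i-\ell\,(d_i+\dots+d_{m-1}),\qquad E^\circ=\{[a_i,b_i^\circ]\}.$$

The integer $d_k$ plays the role of the number of Fabricius–McCoy strings at nesting level $k$.

**Theorem 5.** *For every nested $E$,*

$$G_E(y)=G_{E^\circ}(y)\prod_{k=1}^{m-1}e_k(y_1^\ell,\dots,y_m^\ell)^{d_k}.\tag{6.1}$$

*If $a_m-a_1<\ell$ and $b_1^\circ-b_m^\circ<\ell$, then $G_{E^\circ}=\sum_b y^{b-a}$, summed over the distinct permutations $b$ of $(b_1^\circ,\dots,b_m^\circ)$.*

Thus each string at level $k$ multiplies the size of the tower by $\binom mk$. For fixed $m$, only finitely many permutations $v_{E^\circ}$ occur, up to rotation of the affine Dynkin diagram.

*Proof.* Let $E^+$ be nested, and let $E$ arise by shortening its last $r$ intervals by $\ell$. We claim that

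$$K(E_\lambda,E)=\sum_{|I|=r}K(E_{\lambda+\ell 1_I},E^+),\tag{6.2}$$

where $1_I$ is the indicator vector of $I\subset\{1,\dots,m\}$. This says that $G_E=G_{E^+}\,e_r(y^{-\ell})$. Lengthening all intervals by $\ell$ multiplies $G$ by $(y_1\cdots y_m)^\ell$, so (6.1) follows by induction.

To prove (6.2) we work near a point $w_0\ne0,\infty$ of the $w$-line. There a pair in $\mathcal P$ is a module over $A=\mathcal O[\eta]/(\chi)$, where $\eta$ acts as $\theta$ and $\chi(\eta)=\prod_i(\eta-\epsilon\delta_i)$.

Let $\mathcal H$ be the stack of the following data:

- a pair $V^+\in\mathcal P$ on which $\theta$ is cyclic near $w_0$, so that locally $V^+\cong A$;
- a monic divisor $g$ of $\chi$, of degree $r$;
- a polynomial $\omega(\eta)$ of degree less than $r$, with $\omega(0)$ near $w_0$.

These define a subbundle $V=(w-\omega(\eta),\,g(\eta))\,V^+$, which equals $V^+$ away from $w_0$. Let $p_1,p_2:\mathcal H\to\mathcal P$ send the data to $V^+$ and to $V$.

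*The map $p_2$ is smooth.* Since $A$ is a Frobenius algebra over $\mathcal O$, we have $\mathrm{Hom}_A(V,A)\cong\mathrm{Hom}_{\mathcal O}(V,\mathcal O)$. The local embedding $V\to A$ therefore extends to any infinitesimal deformation of $V$. Its cokernel is flat, with basis $1,\eta,\dots,\eta^{r-1}$. This determines $\omega$ and $g$, and $g$ divides $\chi$. Gluing $A$ to $V$ away from $w_0$ gives the deformed $V^+$.

For $\epsilon\ne0$ we have $g=\prod_{i\in I}(\eta-\epsilon\delta_i)$ for some $I$, and the modification lowers the degrees of the eigenlines in $I$ by $\ell$. On each of these branches $p_1$ is smooth, with fibre coordinate $\omega$. Taking limits gives the following identity of cycles on $\{g=\eta^r\}$:

$$p_2^*\lim\Lambda_\lambda=\sum_{|I|=r}p_1^*\lim\Lambda_{\lambda+\ell1_I}.$$

We compare coefficients on the component lying over $\mathcal N_{E^+}$. It is nonempty, because a generic $\theta$ of nested type is cyclic at $w_0$.

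The kernels of the powers of $\theta$ filter $V^+$, and the graded pieces are the segments of $E^+$ in order. Locally these pieces are spanned by $\eta^{m-1},\dots,\eta,1$. The ideal $(w-\omega(\eta),\eta^r)$ multiplies the last $r$ of them by $w-\omega(0)$ and leaves the others unchanged. The new degrees still decrease weakly, so the filtration of $V$ splits and $V$ has type $E$. This proves (6.2).

Under the last hypothesis of the theorem, $v_{E^\circ}$ is the longest element of the finite group $S_m\subset W$. The cells $u\in S_m$ form the open substack of $\mathcal B$ consisting of a trivial bundle with two flags, on which $\theta$ is a constant matrix.

Near a regular nilpotent $\theta$, both flags are determined by $\theta$ and $\epsilon$. Each family is then the space of cyclic matrices with characteristic polynomial $\chi$, which is smooth over the disc. Hence $c(u,v_{E^\circ})=1$ for $u\in S_m$, and it vanishes for all other $u$. ∎

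### 6.2 Interpolation formula

For $m=2$, relation (2.3) contains the interpolation formula of [1]. Take $E$ nested and $\Theta$ upper triangular with entry $p(z)$. Put $\rho=x_1/x_2$ and $f=F_1/F_2$. Then (2.3) reads

$$\rho f(tz)-f(z)+p(z)\;\propto\;\frac{T_0(z)}{F_2(z)F_2(tz)}.$$

Replace $z$ by $t^kz$, multiply by $\rho^k$ and sum over $k$. Since $\rho^\ell=1$ and $\rho\,p(tz)=p(z)$, the terms with $f$ cancel:

$$p(z)\;\propto\;\sum_{k=0}^{\ell-1}\frac{\rho^k\,T_0(t^kz)}{F_2(t^kz)\,F_2(t^{k+1}z)}.$$

This is the quantisation condition for the string centres in [1, §7.3]. Here $F_2$ is the regular part of the Q function and $p$ is the Drinfeld polynomial. In higher rank the matrix $\Theta$ takes the place of $p$.

### 6.3 Number of distinct eigenvalues

Take all $x_i$ equal, and consider all sectors with $\lambda_1\equiv\dots\equiv\lambda_m\equiv r\pmod\ell$, where $N\equiv mr\pmod\ell$. If $q^\ell=1$ these are sectors of the periodic chain. Let $D_N$ be the total number of distinct eigenvalues in them, for generic inhomogeneities.

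**Corollary 6.** *With $\zeta_j=e^{i\pi(m+1-2j)/(m+1)}$,*

$$D_N=\ell^{-m}\sum_{y_1^\ell=\zeta_1,\dots,y_m^\ell=\zeta_m}\frac{(y_1+\dots+y_m)^N}{(y_1\cdots y_m)^{r}}\;\sim\;\ell^{1-m}\left(\frac{\sin\frac{m\pi}{(m+1)\ell}}{\sin\frac{\pi}{(m+1)\ell}}\right)^{\!N}.$$

*Proof.* Every $E$ that occurs is nested, with all $a_i$ equal and all $b_i^\circ$ equal. By Theorem 5, $G_E$ is $(y_1\cdots y_m)^r$ times a monomial in the $e_k(y^\ell)$, $1\le k\le m$.

By (2.6), $\sum_E\deg_Y\Xi_E\cdot G_E$ is the part of $(\sum_jy_j)^N$ in which all exponents are congruent to $r$. Evaluate this identity at $y_j^\ell=\zeta_j$, where every $e_k(y^\ell)$ equals $1$. This gives the exact formula.

The $y_j$ are distinct points among $(m+1)\ell$ equally spaced points of the unit circle, and every $(m+1)$th point is excluded. The modulus of their sum is largest exactly when they are consecutive. There are $\ell$ such choices, and they contribute equally because $N\equiv mr$. ∎

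## 7 Applications at root of unity: examples

*Example 1.* For $m=2$ the last hypothesis of Theorem 5 always holds. A multisegment that is not nested has $v_E=e$, and so is non-degenerate.

Take $N=10$, $q=e^{i\pi/3}$, $\kappa=1$ and $\lambda=(7,3)$, so that $E_\lambda=\{[0,7],[2,5]\}$. There are five admissible $E\ge E_\lambda$. Theorem 5 gives their multiplicities, and (2.6) gives their degrees recursively.

| $E$ | $\deg_Y\Xi_E$ | $K(E_\lambda,E)$ |
|---|---|---|
| $[0,10],[2,2]$ | $1$ | $2$ |
| $[2,11],[3,4]$ | $10$ | $1$ |
| $[0,8],[2,4]$ | $45-1-10=34$ | $1$ |
| $[2,10],[3,5]$ | $45-1-10=34$ | $1$ |
| $[0,7],[2,5]$ | $40$ | $1$ |

The decomposition $120=1\times2+10+34+34+40$ agrees term by term with the row $M=3$ of Table 1 in [1].

*Example 2.* Let $m=3$ and $\ell\ge3$. Suppose that $E$ is nested, with $a=(0,1,2)$ and $b^\circ=(b+2,b+1,b)$. The sectors involved are not commensurate, and the tower has $6\cdot3^{d_1+d_2}$ states.

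*Example 3.* Let $m=3$ and $\ell\ge4$, with distinct exponents at each end and large $N$. For $v=s_0s_1s_2s_0$ the multisegment $E(v)$ is admissible and not nested. Since $P_{e,v}(1)=2$, inequality (4.3) shows that its eigenvalues are degenerate in the sector $E(e)$. So from $m=3$ on there are degeneracies outside the towers of Theorem 5.

## 8 Conclusion

We have described the transfer-matrix spectrum of the $U_q(\widehat{\mathfrak{gl}}_m)$ chain at root of unity for all diagonal twists and all sectors. The eigenvalues are the solutions of the twisted Wronskian relation (2.3). Their families are labelled by admissible multisegments, and their degeneracies are the numbers $c(u,v)$. The interpolation formula and the binomial towers of [1] are recovered for $m=2$.

**Outlook.** Three questions remain open here.

- Our multiplicities are algebraic, and we have not determined the Jordan structure.
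- For the homogeneous chain we have proved completeness and the factorisation (2.6). We have not excluded further coincidences among the roots of the $\Xi_E$.
- Beyond Theorem 5 we do not have a combinatorial rule for $c(u,v)$.

## Appendix A: Admissible multisegments

We prove Theorem 1(i). Lengths must be non-negative, because the bundle of a triple is generated by global sections.

### A.1 Periodic multisegments do not occur

Suppose that the type of a triple contains $(xt^j,k)$ for all $j$, with $k\ge1$. Put $n=\sigma^\ell-x^\ell$. Let $V'\subset V$ be the sum of the line bundles of degree at least $k$, and let $V''=V/V'$. Write $n'$ and $n''$ for the induced maps.

On the graded piece of degree $k$, $\sigma$ is a constant matrix having all the $xt^j$ as eigenvalues. So $\mathrm{coker}\,n'$ surjects onto $\mathcal O(k)^\ell$. It follows that $\ker n'$, $\ker n$ and $\mathrm{coker}\,n$ have rank at least $\ell$.

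The $f_j$ generate $V$, so $f_0,\dots,f_{\ell-1}$ generate $\mathrm{coker}\,n$. Hence $\mathrm{coker}\,n\cong\mathcal O^\ell$. In the exact sequence

$$\ker n''\to\mathrm{coker}\,n'\to\mathrm{coker}\,n\to\mathrm{coker}\,n''\to0$$

the middle map vanishes, since $V'$ is a sum of line bundles of positive degree. Thus $\ker n''$ surjects onto $\mathcal O(k)^\ell$.

The rank of $\ker n''$ equals that of $\mathrm{coker}\,n''$, which is at most $\ell$. The surjection is therefore an isomorphism. But $\mathcal O(k)$ does not embed in $V''$, a contradiction.

### A.2 Admissible multisegments occur

Let all lengths be non-negative. For generic $\Theta$ the operator $\sigma$ is cyclic on $V_0$ and on $V_\infty$, as in Section 5.1. For generic $F$ the determinant in (2.3) then vanishes at neither point. This settles $N=0$, and we proceed by induction on $N$.

Call a segment of $E$ with length $j\ge1$ and exponent $\xi$ at $\infty$ *removable* if no segment with exponent $\xi/t$ at $\infty$ has length at least $j$. Since $E$ is not periodic, some segment of maximal length is removable.

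Choose a removable segment of minimal length $j$. Shorten it by one, keeping its exponent at $0$. This gives a segment $s'$ and a multisegment $E'$.

The multisegment $E'$ is not periodic. Otherwise $s'$ would complete a period of length $j-1\ge1$. The member of that period with exponent $\xi$ at $\infty$ would then be removable in $E$, contrary to minimality.

By induction there is a solution $(\Theta',F')$ of type $E'$. We may take $\Theta'$ upper triangular for an order by decreasing length in which $s'$ precedes its copies.

An entry of $\Theta'$ from $s'$ to another segment attains its maximal degree only if that segment has the same exponent at $\infty$ and length at least $j-1$. By removability such a segment is a copy of $s'$, and the entry vanishes by triangularity. Hence $\Theta'\in\mathrm{End}(E)$.

Viewed as data for $E$, the pair $(\Theta',F')$ has the same determinant as before, with an additional simple zero at $\infty$. A small generic perturbation moves this zero to a large finite value and moves the others only slightly. The perturbed determinant is proportional to an element of $\Phi$, so we have a solution of type $E$. ∎
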